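\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}^1}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ael}{\mathcal{A}^{\rm el}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathbf{id}}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\begin{document}

\title[Quasiconvexity and non-interpenetration in the plane]{Quasiconvexity and non-interpenetration in planar Griffith fracture and nonlinear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

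\subjclass[2020]{49J45, 74B20, 74R10, 46E35, 30C62}
\keywords{Non-interpenetration, Griffith fracture, quasiconvexity, Ciarlet--Ne\v{c}as condition, bi-Sobolev homeomorphisms}

\begin{abstract}
We prove that, in the plane, Morrey's quasiconvexity is necessary and sufficient for the lower semicontinuity of a class of energies which blow up under complete compression. This holds both for elastic deformations and for $SBV$ deformations subject to the Ciarlet--Ne\v{c}as condition. The densities are only assumed to be continuous and comparable with $|F|^p+|F^{-1}|^q\det F$, where $p,q>2$. We obtain minimizers for Griffith fracture with non-interpenetration without polyconvexity, and we solve the planar case of the first problem on Ball's list for this class of densities. We also compute the relaxation of non-quasiconvex elastic energies, and we approximate bi-Sobolev homeomorphisms by locally bi-Lipschitz ones. The proof rests on an injective extension of Jordan curves with a linear energy bound, and on a procedure which removes short cracks without creating overlaps.
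\end{abstract}
\maketitle

\section{Introduction}

A model of finite elasticity must keep matter from collapsing and from overlapping. The first requirement is imposed on the stored energy density, in the form
\begin{equation}\label{eq:blowup}
W(F)\to+\infty\quad\text{as }\det F\to0^+,\qquad W(F)=+\infty\quad\text{if }\det F\le0 .
\end{equation}
The second is imposed on the deformation $y\colon\Omega\to\R^d$, through the inequality of {\sc Ciarlet} and {\sc Ne\v{c}as} \cite{CN}
\begin{equation}\label{eq:CNintro}
\int_\Omega\det\nabla y\dd x\le|y(\Omega)| .
\end{equation}
For a brittle body, $y$ may jump across a crack $J_y$. In the plane one then minimizes the Griffith energy
\begin{equation}\label{eq:griffith}
\mathcal E(y)=\int_\Omega W(\nabla y)\dd x+\HH(J_y)
\end{equation}
among special functions of bounded variation which satisfy \eqref{eq:CNintro}. This model is due to {\sc Giacomini} and {\sc Ponsiglione} \cite{GP}. Its behavior at small strains was studied by {\sc Almi}, {\sc Davoli}, and {\sc Friedrich} \cite{ADF}. As they recall, a more basic question is open even without cracks: for which densities satisfying \eqref{eq:blowup} does the direct method produce minimizers?

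For finite densities of polynomial growth, lower semicontinuity is equivalent to the quasiconvexity of {\sc Morrey} \cite{Morrey}, and {\sc Ambrosio} \cite{Amb} extended this to $SBV$. Under \eqref{eq:blowup}, the existence theory relies on the stronger condition of polyconvexity, both in elasticity \cite{Ball77,CN} and in fracture \cite{GP,DL}. Proving existence for quasiconvex densities satisfying \eqref{eq:blowup} is Problem~1 in {\sc Ball}'s list \cite{Ball02}; see also the survey \cite{BKsurvey}. The difficulty is that quasiconvexity can only be tested on Lipschitz maps with affine boundary values. The usual ways of producing such maps (cut-off, truncation, and the filling of small cracks) all take convex combinations, and these destroy the sign of the determinant.

The closest results known to us are the following. In the plane, injective cut-off techniques were developed for uniformly bi-Lipschitz sequences by {\sc Bene\v{s}ov\'a} and {\sc Kru\v{z}\'ik} \cite{BK}, and for uniformly quasiconformal sequences by {\sc Bene\v{s}ov\'a} and {\sc Kampschulte} \cite{BKa}. A bound on the energy provides neither kind of uniformity. {\sc Astala}, {\sc Faraco}, {\sc Guerra}, {\sc Koski}, and {\sc Kristensen} \cite{AFGKK} obtained planar lower semicontinuity theorems under a strengthening of Morrey's condition, called principal quasiconvexity. {\sc Conti} and {\sc Dolzmann} \cite{CD} computed the relaxation under \eqref{eq:blowup} when the quasiconvex envelope is polyconvex. We know of no result for cracked bodies with non-interpenetration beyond polyconvexity.

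In this paper we settle the planar problem for all continuous densities which are comparable with
\begin{equation}\label{eq:Theta}
\Theta(F):=|F|^p+|F^{-1}|^q\det F,\qquad p,q>2 .
\end{equation}
The two terms are the Sobolev energies of the deformation and of its inverse. This is the growth under which {\sc Ball} \cite{Ball81} proved invertibility, and it implies \eqref{eq:blowup}. It restricts $W$ only at extreme strains, so frame-indifferent densities with one or several wells are included. In simplified form, our first result is the following; see Theorems \ref{thm:lower}--\ref{thm:existence}.

\begin{theorem}\label{thm:meta1}
Let $W$ be continuous and comparable with $\Theta$. The energy \eqref{eq:griffith} is lower semicontinuous on planar deformations satisfying \eqref{eq:CNintro}, with or without cracks, if and only if $W$ is quasiconvex. In that case the fracture problem and the elastic problem have minimizers.
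\end{theorem}

Here quasiconvexity is tested on Lipschitz maps only. This is possible because of our second result; see Theorem \ref{thm:approx}.

\begin{theorem}\label{thm:meta2}
Every planar homeomorphism $y\in W^{1,p}$ with $y^{-1}\in W^{1,q}$ and positive Jacobian is the limit of locally bi-Lipschitz homeomorphisms $y_k$, in the sense that $y_k\to y$ in $W^{1,p}$ and $y_k^{-1}\to y^{-1}$ in $W^{1,q}$.
\end{theorem}

The approximation of $y$ alone is due to {\sc Iwaniec}, {\sc Kovalev}, and {\sc Onninen} \cite{IKO}, who asked whether the inverses can be made to converge too, and to {\sc Hencl} and {\sc Pratelli} \cite{HP} in $W^{1,1}$. To our knowledge, simultaneous approximation was known for bi-Lipschitz maps \cite{DP} and for $p=q=1$ \cite{Pratelli}.

Both theorems come from one construction. Given a parametrized Jordan curve, we fill it by composing the Riemann map with the inverse of a Beurling--Ahlfors extension \cite{BA}. {\sc Kovalev} \cite{Kov12,Kov19} used this composition to obtain linear bounds for bi-Lipschitz extensions. We show in Proposition \ref{prop:fill} that it also satisfies linear \emph{integral} bounds for the map and for its inverse, with no assumption on the shape of the curve. Linearity allows us to refill any set which carries little energy, however concentrated that energy is. The bound for the inverse uses a two-point inequality, related to the construction of the inverse in \cite{Ball81}, which remains true in the presence of short cracks. With it we remove such cracks injectively; without injectivity this was done in the plane in \cite{CFI}. The conclusion then follows by the blow-up method of \cite{FM}.

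Our results are limited in two respects. The method is conformal and says nothing about three dimensions. It also uses the form \eqref{eq:Theta} of the growth, and does not cover densities comparable with $|F|^p+(\det F)^{-s}$.

The paper is organized as follows. Section \ref{sec:prel} collects notation and classical facts, and Section \ref{sec:results} contains the precise statements. The two-point inequality and the filling of curves are proved in Section \ref{sec:structure}. Section \ref{sec:approx} treats elastic deformations, and Section \ref{sec:lower} is devoted to cracks and to the lower bound.

\section{Preliminaries and notation}\label{sec:prel}

\subsection{Basic notation}
Throughout, $\Omega\subset\R^2$ is a bounded connected Lipschitz domain. We write $B(x,\rho)$ for open discs, $B_\rho=B(0,\rho)$, and $|E|$ for Lebesgue measure. Matrices carry the Frobenius norm, so that $|F^{-1}|=|F|/\det F$ when $\det F>0$. We fix $p,q>2$ and an auxiliary exponent $r\in(2,q)$. Unless stated otherwise, constants $c,C>0$ depend only on these exponents. The centered Hardy--Littlewood maximal operator is denoted by $\mathrm M$.

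We set $\Theta(F)=+\infty$ if $\det F\le0$. For $\det F>0$ we have
\begin{equation}\label{eq:Thetafacts}
\Theta(F)\ge c,\qquad \Theta(F)\ge c\,(\det F)^{1-q/2},
\end{equation}
and $\Theta(F)=|F|^p+|F|^q(\det F)^{1-q}$ is a convex function of $(F,\det F)$. Multiplying $F$ on either side by a fixed matrix with positive determinant changes $\Theta(F)$ by at most a bounded factor.

\subsection{Function spaces}
We refer to \cite{AFP} for the space $SBV$. A map $y\in SBV(D;\R^2)$ is identified with its approximate limit wherever this exists. Maps in $W^{1,p}$ are identified with their continuous representatives. By \cite[Theorem 3.108]{AFP}, for almost every line parallel to a given axis, $y$ is approximately continuous at all points of the line outside $J_y$. It is also absolutely continuous on the closed subsegments which miss $J_y$, with derivative given by $\nabla y$. In polar coordinates the same holds for almost every circle with a given center.

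We use Ambrosio's compactness theorem in the following form \cite[Theorems 4.7, 4.8 and Corollary 5.31]{AFP}. If $\|y_k\|_\infty+\|\nabla y_k\|_p+\HH(J_{y_k})$ is bounded, then a subsequence converges in $L^1$ to some $y\in SBV$, and
\begin{equation}\label{eq:Ambrosio}
\begin{gathered}
\nabla y_k\rightharpoonup\nabla y\ \text{ in }L^p,\qquad \det\nabla y_k\rightharpoonup\det\nabla y\ \text{ in }L^{p/2},\\
\HH(J_y)\le\liminf_k\HH(J_{y_k}).
\end{gathered}
\end{equation}

\subsection{Area formula and degree}
For $y\in SBV(D;\R^2)$, the image $y(E)$ of a set $E$ is taken over its points of approximate differentiability. Suppose that $\det\nabla y>0$ a.e. By the area formula, the inequality $\int_D\det\nabla y\le|y(D)|$ is equivalent to injectivity outside a null set \cite{GP}, and also to
\begin{equation}\label{eq:CNweak}
\int_D\varphi(y)\det\nabla y\dd x\le\int_{\R^2}\varphi\dd w\qquad\text{for all }\varphi\in C_c(\R^2),\ \varphi\ge0 .
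\end{equation}
In that case the change of variables formula holds with multiplicity one, and preimages of null sets are null.

If $y\in W^{1,p}(B_1;\R^2)$ and $\det\nabla y>0$ a.e., then almost every $w\notin y(\partial B_1)$ has exactly $\deg(y,B_1,w)$ preimages \cite{Ball81}. If a planar $W^{1,p}$-homeomorphism satisfies $\int\Theta(\nabla y)<\infty$, then $y^{-1}\in W^{1,q}$ and $\nabla y^{-1}=(\nabla y)^{-1}\circ y^{-1}$, see \cite{HK}.

\subsection{Conformal maps}\label{sub:conformal}
We identify $\R^2$ with $\mathbb C$. A conformal map $\Phi$ of $B_1$ onto a Jordan domain $U$ extends to a homeomorphism of the closures. Put $d(z)=\dist(\Phi(z),\partial U)$. We use three classical facts \cite{Pom,GM}.

\emph{Koebe's theorem.} The quantity $d(z)$ is comparable with $(1-|z|)|\Phi'(z)|$. On each compact subset of $B_1$, $|\Phi'|$ is comparable with $|\Phi'(0)|$, and $|\Phi-\Phi(0)|\le C|\Phi'(0)|$.

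\emph{Beurling's estimate.} If an arc $I\subset\partial B_1$ has harmonic measure at least $c_0$ at $z$, then for some $K=K(c_0)$
\begin{equation}\label{eq:Beurling}
\diam\Phi(I)\ge d(z)/K,\qquad \dist(\Phi(z),\Phi(I))<Kd(z).
\end{equation}

\emph{Rad\'o's theorem.} If Jordan curves $\gamma_k\colon\partial B_1\to\R^2$ converge uniformly to $\id$, then the conformal maps onto their interiors with $\Phi_k(0)=0$ and $\Phi_k'(0)>0$ converge to $\id$ uniformly on $\overline{B_1}$.

\section{Setting and main results}\label{sec:results}

\subsection{Deformations and energy densities}

\begin{definition}[Admissible deformations]
Let $D\subset\R^2$ be open and bounded. A map $y\in SBV(D;\R^2)$ satisfies the \emph{Ciarlet--Ne\v{c}as condition} if
\begin{equation}\label{CN}\tag{CN}
\det\nabla y>0\ \text{ a.e.}\qquad\text{and}\qquad\int_D\det\nabla y\dd x\le|y(D)| .
\end{equation}
We denote by $\A(D)$ the set of bounded maps $y\in SBV(D;\R^2)$ which satisfy \eqref{CN} and $\int_D\Theta(\nabla y)\dd x+\HH(J_y)<\infty$. The \emph{elastic} deformations are $\Ael(D):=\A(D)\cap W^{1,p}(D;\R^2)$.
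\end{definition}

Let $W\colon\R^{2\times2}\to[0,+\infty]$. We assume that, for some $C_W\ge1$,
\begin{equation}\label{W}\tag{W}
W\text{ is continuous on }\{\det F>0\},\qquad C_W^{-1}\Theta-C_W\le W\le C_W\Theta .
\end{equation}

\begin{definition}[Quasiconvexity]
The density $W$ is \emph{quasiconvex} if
\[
\int_{B_1}W(F+\nabla\varphi)\dd x\ge|B_1|\,W(F)\qquad\text{whenever }\det F>0\text{ and }\varphi\in W_0^{1,\infty}(B_1;\R^2).
\]
For general $W$ and $\det F>0$ we set
\[
W^{\rm qc}(F):=\inf\Big\{\frac1{|B_1|}\int_{B_1}W(\nabla\phi)\dd x\colon\ \phi\text{ bi-Lipschitz on }\overline{B_1},\ \phi(x)=Fx\text{ on }\partial B_1\Big\}.
\]
\end{definition}

Writing $\phi=F\tilde\phi$ shows that $W^{\rm qc}$ is an infimum of continuous functions, hence Borel. We will see in Corollary \ref{cor:test} that $W$ is quasiconvex if and only if $W=W^{\rm qc}$.

\subsection{Lower semicontinuity, relaxation, and existence}

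\begin{theorem}[Lower bound]\label{thm:lower}
Assume \eqref{W}. Let $(y_k)\subset\A(\Omega)$ be bounded in $L^\infty$, with $y_k\to y$ in $L^1$ and $\sup_k\mathcal E(y_k)<\infty$. Then $y\in\A(\Omega)$ and
\begin{equation}\label{eq:lower}
\liminf_{k\to\infty}\int_\Omega W(\nabla y_k)\dd x\ge\int_\Omega W^{\rm qc}(\nabla y)\dd x .
\end{equation}
Inequality \eqref{eq:lower} also holds for every sequence $y_k\rightharpoonup y$ in $W^{1,p}(\Omega;\R^2)$ with bounded energy, whether or not it satisfies \eqref{CN}.
\end{theorem}

\begin{theorem}[Relaxation and characterization]\label{thm:relax}
Assume \eqref{W}. For every $y\in\Ael(\Omega)$ there are $y_k\in\Ael(\Omega)$, equal to $y$ near $\partial\Omega$, such that $y_k\rightharpoonup y$ in $W^{1,p}$ and
\[
\lim_{k\to\infty}\int_\Omega W(\nabla y_k)\dd x=\int_\Omega W^{\rm qc}(\nabla y)\dd x .
\]
Consequently, the following are equivalent:
\begin{itemize}
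\item[(i)] $W$ is quasiconvex;
\item[(ii)] $\mathcal E$ is lower semicontinuous on $\A(\Omega)$ along bounded sequences converging in $L^1$;
\item[(iii)] $\mathcal E$ is sequentially weakly lower semicontinuous on $\Ael(\Omega)$.
\end{itemize}
\end{theorem}

In the next statement, $V\colon\overline\Omega\times\R^2\to[0,\infty)$ is a continuous potential of applied forces. As in \cite{GP,DL}, a body which can break is kept inside a container.

\begin{theorem}[Existence of minimizers]\label{thm:existence}
Let $W$ be quasiconvex and satisfy \eqref{W}. The functional $\mathcal E(y)+\int_\Omega V(x,y)\dd x$ attains its minimum in each of the following classes.
\begin{itemize}
\item[(a)] The maps $y\in\A(\Omega)$ with values in $\mathcal K$ and $y=h$ on $D$. Here $\mathcal K\subset\R^2$ is compact, $D\subset\Omega$ is open, and $h\in\A(\Omega)$ takes values in $\mathcal K$.
\item[(b)] The maps $y\in W^{1,p}(\Omega;\R^2)$ with $y=h$ on $\Gamma$, with or without the constraint \eqref{CN}. Here $\emptyset\ne\Gamma\subset\partial\Omega$ and $h\in\Ael(\Omega)$.
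\end{itemize}
\end{theorem}

Elements of $\Ael(\Omega)$ are homeomorphisms onto their images, by Lemma \ref{lem:twopoint} below. They can be approximated as follows.

\begin{theorem}[Density of locally bi-Lipschitz maps]\label{thm:approx}
For every $y\in\Ael(\Omega)$ there are locally bi-Lipschitz homeomorphisms $y_k\colon\Omega\to y(\Omega)$ with $y_k-y\in W^{1,p}_0(\Omega;\R^2)$ such that
\[
y_k\to y\ \text{ in }W^{1,p}(\Omega),\qquad y_k^{-1}\to y^{-1}\ \text{ in }W^{1,q}(y(\Omega)),
\]
and $W(\nabla y_k)\to W(\nabla y)$ in $L^1(\Omega)$ for every $W$ satisfying \eqref{W}.
\end{theorem}

\section{Structural results for injective maps}\label{sec:structure}

\subsection{A two-point inequality}
For $v\in\A(D)$ and a measurable set $E\subset D$, define $g_E\colon\R^2\to[0,\infty)$ by $g_E(v(x))=|(\nabla v(x))^{-1}|$ for $x\in E$, and $g_E=0$ outside $v(E)$. By the change of variables formula and the maximal theorem,
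\begin{equation}\label{eq:g}
\int_{\R^2}(\mathrm Mg_E^r)^{q/r}\dd w\le C\int_{\R^2}g_E^q\dd w\le C\int_E\Theta(\nabla v)\dd x,\qquad\int_{\R^2}g_E\dd w=\int_E|\nabla v|\dd x .
\end{equation}
To measure how close a point is to the crack, we put $\mu=\HH|_{J_v}$ and consider the open sets
\[
O_\lambda:=\{x\in\R^2\colon\mu(B(x,\rho))>\lambda\rho\text{ for some }\rho>0\},\qquad0<\lambda<1 .
\]
They increase as $\lambda$ decreases. Since $J_v$ is rectifiable, $\HH(J_v\setminus O_\lambda)=0$. We fix a small universal constant $\kappa\le10^{-3}$. The $5r$-covering lemma gives the following two facts.
\begin{itemize}
\item[(O1)] $O_\lambda$ is covered by discs whose radii add up to at most $5\HH(J_v)/\lambda$.
\item[(O2)] If $a\notin O_{\kappa\lambda}$ and $\rho>0$, then $O_\lambda\cap B(a,\rho)$ is covered by discs whose radii add up to at most $10\kappa\rho$.
\end{itemize}
For (O2), note that $x\in B(a,\rho)$ and $\mu(B(x,t))>\lambda t$ imply $\lambda t<\kappa\lambda(t+\rho)$, hence $t<\rho$. Thus a disjoint family of such discs has total radius at most $\mu(B(a,2\rho))/\lambda\le2\kappa\rho$.

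\begin{lemma}[Two-point inequality]\label{lem:twopoint}
Let $0<t\le|a-b|$, and assume one of the following.
\begin{itemize}
\item[(a)] $D$ is connected, $v\in\Ael(D)$, $a,b\in D$, and $B(a,t)\subset E\subset D$.
\item[(b)] $v\in\A(B_8)$, $\lambda\le\kappa$, $t\le1$, the points $a,b\in B_2\setminus O_{\kappa\lambda}$ are points of approximate continuity of $v$, and $B(a,t)\setminus O_\lambda\subset E\subset B_8$.
\end{itemize}
If $v(a),v(b)\in B(w,\rho)$, then
\begin{equation}\label{eq:twopoint}
t\le C\rho^{1-2/r}\|g_E\|_{L^r(B(w,\rho))}\le C\rho\,\big(\mathrm Mg_E^r(w)\big)^{1/r}.
\end{equation}
In particular, $v(a)\ne v(b)$.
\end{lemma}

\begin{proof}
Let $T$ be the set of $\tau\in(0,t)$ such that $\partial B(a,\tau)$ misses $O_\lambda$. In case (a) we have $T=(0,t)$, and in case (b) we have $|T|\ge t/2$ by (O2). Put $\pi(x)=|T\cap(|x-a|,\infty)|$. This function is $1$-Lipschitz, $\pi(a)-\pi(b)\ge t/2$, and $\nabla\pi=0$ a.e.\ outside $E$.

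\emph{Step 1: Transport of $\pi$ to the deformed configuration.} Define a vector field by $Z(v(x))=(\nabla v(x))^{-T}\nabla\pi(x)$, and $Z=0$ outside the image of $v$. Then $|Z|\le g_E$. For a.e.\ $\tau\in T$ the circle $\partial B(a,\tau)$ misses $J_v$, and $v$ is absolutely continuous on it. Hence, for $\varphi\in C_c^\infty(\R^2)$,
\[
\int_{\R^2}Z\wedge\nabla\varphi\dd w=\int\nabla\pi\wedge\nabla(\varphi\circ v)\dd x=-\int_T\Big(\oint_{\partial B(a,\tau)}{\rm d}(\varphi\circ v)\Big)\dd\tau=0 .
\]
Therefore $Z=\nabla X$ for a continuous function $X\in W^{1,q}_{\rm loc}(\R^2)$.

\emph{Step 2: The function $h:=X\circ v-\pi$.} Let $X_n$ be mollifications of $X$. They converge locally uniformly. Moreover,
\[
\int|\nabla X_n(v)-\nabla X(v)|\,|\nabla v|\dd x=\int_{\R^2}|\nabla X_n-\nabla X|\,g\dd w\to0,
\]
where $g$ is the function $g_E$ for the whole domain, which lies in $L^1\cap L^q\subset L^{q'}$. Since $(\nabla v)^TZ(v)=\nabla\pi$ a.e., the chain rule for $X_n\circ v$ gives in the limit $h\in BV$ and $|Dh|\le4\|X\circ v\|_\infty\,\mu$.

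In case (a), $h$ is therefore constant. We claim that $h(a)=h(b)$ in case (b) as well. Suppose, for instance, that $h(a)<h(b)$. By the coarea formula, there is a level between these values such that the superlevel set $S$ satisfies $\partial^*S\subset J_v$ up to an $\HH$-null set. The relative isoperimetric inequality gives
\[
\min\{|B(a,\varrho)\cap S|,\,|B(a,\varrho)\setminus S|\}\le C\kappa^2\varrho^2\qquad\text{for all }0<\varrho\le6 .
\]
The set $S$ has density $0$ at $a$. By continuity in $\varrho$, the minimum is always the first term if $\kappa$ is small. Thus $|B_4\cap S|\le C\kappa^2$. The same argument at $b$ gives $|B_4\setminus S|\le C\kappa^2$, a contradiction.

\emph{Step 3: Conclusion.} We have shown that $X(v(a))-X(v(b))=\pi(a)-\pi(b)\ge t/2$. Morrey's inequality for $X$ on $B(w,\rho)$ yields \eqref{eq:twopoint}. If $v(a)=v(b)$, letting $\rho\to0$ gives a contradiction.
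\end{proof}

\subsection{Filling a Jordan curve}
For an injective curve $\gamma$ and $\delta\in(0,\infty]$ we define
\[
G_\gamma^\delta(w):=\sup\Big\{\frac{|a-b|}\rho\colon\ |a-b|\le\delta,\ \ \gamma(a),\gamma(b)\in B(w,\rho)\Big\},\qquad G_\gamma:=G^\infty_\gamma .
\]
Lemma \ref{lem:twopoint} is designed to bound this quantity.

\begin{proposition}[Filling]\label{prop:fill}
Let $\gamma\in W^{1,p}(\partial B_1;\R^2)$ be a positively oriented Jordan curve with interior $U$. There is an orientation-preserving homeomorphism $f\colon\overline{B_1}\to\overline U$, equal to $\gamma$ on $\partial B_1$ and locally bi-Lipschitz in $B_1$, with the following properties.
\begin{itemize}
\item[(i)] $\int_{B_1}|\nabla f|^p\dd x\le C\int_{\partial B_1}|\gamma'|^p\dd\HH$, and $|\nabla f^{-1}|\le CG_\gamma$ a.e.\ in $U$.
\item[(ii)] If $\gamma$ is bi-Lipschitz near $a_0\in\partial B_1$, then $\nabla f$ and $(\nabla f)^{-1}$ are bounded near $a_0$.
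\item[(iii)] If $\gamma_k\to\id$ uniformly, then the corresponding maps $f_k$ converge to $\id$ in $C^1_{\rm loc}(B_1\setminus\{0\})$. Moreover, let $\delta>0$ be small and $A_\delta=B_1\setminus B_{1-\delta}$. For large $k$,
\[
\int_{A_\delta}|\nabla f_k|^p\dd x\le C\delta\int_{\partial B_1}|\gamma_k'|^p\dd\HH,\qquad|\nabla f_k^{-1}|\le CG^{9\delta}_{\gamma_k}\ \text{ in }f_k(A_\delta).
\]
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: Construction.} Let $\Phi\colon B_1\to U$ be the conformal map which agrees with $\gamma$ at the three cube roots of unity. Define $\psi\colon\R\to\R$ by $\Phi(e^{i\xi})=\gamma(e^{i\psi(\xi)})$ and $\psi(0)=0$. It is an increasing homeomorphism, it commutes with translation by $2\pi$, and it fixes $\frac{2\pi}3\mathbb Z$. In particular $|\psi(\xi)-\xi|\le2\pi/3$. We denote its modulus of continuity by $\omega$, and write $\gamma'(\theta)$ for the derivative of $\gamma(e^{i\theta})$.

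For $x\in\R$ and $s\ge0$ put
\[
P_\pm=\int_0^1\psi(x\pm ts)\dd t,\qquad\Psi(x+is)=\tfrac12(P_++P_-)+i(P_+-P_-).
\]
This is a Beurling--Ahlfors extension of $\psi$, normalized so that $\Psi=\id$ when $\psi=\id$. Set
\[
\alpha_\pm=|\psi(x\pm s)-\psi(x)|,\qquad\beta_\pm=|\psi(x\pm s)-P_\pm|\le\alpha_\pm,\qquad\sigma=\alpha_++\alpha_- .
\]
For $s>0$ we have $\partial_xP_\pm=\alpha_\pm/s$ and $\partial_sP_\pm=\pm\beta_\pm/s$. Hence $\det\nabla\Psi=(\alpha_+\beta_-+\alpha_-\beta_+)/s^2$.

Of the two intervals $[x-s,x-s/2]$ and $[x+s/2,x+s]$, let $I$ be one whose image under $\psi$ is shorter, and let $\eta=|\psi(I)|$. By monotonicity, $\beta_\pm\ge\eta/2$ and $\eta\le\sigma/2$. Therefore
\begin{equation}\label{eq:Psi}
|\nabla\Psi|\le\frac{C\sigma}s,\qquad\det\nabla\Psi\ge\frac{\sigma\eta}{2s^2},\qquad|(\nabla\Psi)^{-1}|\le\frac{Cs}\eta .
\end{equation}
Thus $\Psi$ is a local $C^1$-diffeomorphism of the upper half-plane into itself. It equals $\psi$ on $\R$, and $\Psi-\id$ is bounded. So $\Psi$ is proper, and hence a homeomorphism of the closed half-plane.

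The formula $\tilde\Psi(e^{i\zeta})=e^{i\Psi(\zeta)}$, $\tilde\Psi(0)=0$, defines a homeomorphism of $\overline{B_1}$, and $|\tilde\Psi(z)|$ is comparable with $|z|$. We set
\[
f:=\Phi\circ\tilde\Psi^{-1}.
\]
Then $f=\gamma$ on $\partial B_1$. Below we write $z=e^{i(x+is)}$, $w=\Phi(z)$, and $d=d(z)$. Evaluating $\nabla f$ at $\tilde\Psi(z)$, we have
\begin{equation}\label{eq:chain}
|\nabla f|\le C|\Phi'(z)|\,|(\nabla\Psi)^{-1}|,\qquad|\nabla f^{-1}(w)|\le C\,|\nabla\Psi|/|\Phi'(z)| .
\end{equation}
For $s\ge4\pi$, both $\sigma$ and $\eta$ are comparable with $s$. Hence $f$ is bi-Lipschitz near $0$, and in this range $|\nabla f|\le C\diam U\le C\|\gamma'\|_{p}$. For $s\le4\pi$, $|\Phi'(z)|$ is comparable with $d/s$.

\emph{Step 2: The gradient.} Let $s\le4\pi$, and let $J=J(x,s)$ be the middle half of $I$. The arc $e^{iJ}$ has harmonic measure at least $c$ at $z$. By \eqref{eq:Beurling}, $d\le C\int_{\psi(J)}|\gamma'|$. Since $|\psi(J)|\le\eta$, estimates \eqref{eq:Psi}, \eqref{eq:chain} and H\"older's inequality give
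\begin{equation}\label{eq:pointwise}
|\nabla f|\le\frac{Cd}\eta\le C\|\gamma'\|_{L^\infty(\psi(J))},\qquad
|\nabla f|^p\det\nabla\Psi\le\frac{C\sigma d^p}{s^2\eta^{p-1}}\le\frac{C\sigma}{s^2}\int_{\psi(J)}|\gamma'|^p\dd\theta .
\end{equation}
For the second estimate we used $|(\nabla\Psi)^{-1}|^p\det\nabla\Psi=|\nabla\Psi|^p(\det\nabla\Psi)^{1-p}$.

Fix $\xi\in\R$ and put $\ell(\varrho)=\psi(\xi+\varrho)-\psi(\xi-\varrho)$. If $\xi\in J(x,s)$, then $\sigma\le\ell(2s)$. Also $[\xi-s/8,\xi+s/8]\subset I$, so that $\ell(s/8)\le\eta\le\sigma/2$. Hence
\[
\sigma\le2\big(\ell(2s)-\ell(s/8)\big)\qquad\text{whenever }\xi\in J(x,s).
\]
For fixed $s$, the set of such $x$ has measure at most $s$. For $S\le4\pi$ we thus obtain the telescoping bound
\[
\int_0^S\!\!\int_{\{x\colon\xi\in J(x,s)\}}\frac\sigma{s^2}\dd x\dd s\le2\int_0^S\big(\ell(2s)-\ell(s/8)\big)\frac{{\rm d}s}s\le2\int_{S/8}^{2S}\ell(\varrho)\frac{{\rm d}\varrho}\varrho\le C\omega(4S).
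\]
We integrate \eqref{eq:pointwise} over one period in $x$, and apply Fubini's theorem with $\xi=\psi^{-1}(\theta)$. This gives
\begin{equation}\label{eq:collar}
\int_{\tilde\Psi(\{s<S\})}|\nabla f|^p\le C\omega(4S)\int_{\partial B_1}|\gamma'|^p\dd\HH .
\end{equation}
Taking $S=4\pi$ and using the bound for $s\ge4\pi$ proves the first part of (i).

\emph{Step 3: The inverse.} Let $s\le s_0:=\pi/6$. By \eqref{eq:Beurling} there are $\xi_-\in[x-2s,x-s]$ and $\xi_+\in[x+s,x+2s]$ with $|\Phi(e^{i\xi_\pm})-w|<Kd$. Put $a=e^{i\psi(\xi_-)}$ and $b=e^{i\psi(\xi_+)}$. Since $\xi_+-\xi_-\le2\pi/3$, the normalization of $\psi$ gives $\psi(\xi_+)-\psi(\xi_-)\le4\pi/3$. So this arc is comparable with its chord, and $\sigma\le C|a-b|$. By \eqref{eq:Psi} and \eqref{eq:chain},
\begin{equation}\label{eq:inverse}
|\nabla f^{-1}(w)|\le\frac{C|a-b|}d,\qquad\gamma(a),\gamma(b)\in B(w,Kd),\qquad|a-b|\le\omega(4s).
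\end{equation}

For $s\ge s_0$ we have $|\nabla\Psi|\le C$, and hence $|\nabla f^{-1}(w)|\le C/|\Phi'(0)|$. The mean value of $\sigma(\cdot,s_0)$ is $2s_0$. Applying the previous argument at a point where $\sigma(\cdot,s_0)\ge2s_0$, we find $a,b$ with $|a-b|\ge c$. By Koebe's theorem, $\gamma(a),\gamma(b)\in B(w,C|\Phi'(0)|)$. This completes the proof of (i).

\emph{Step 4: Proof of {\rm(ii)} and {\rm(iii)}.} As $\tilde\Psi(z)\to a_0$, the arc $e^{i\psi(J)}$ and the points $a,b$ converge to $a_0$. So (ii) follows from \eqref{eq:pointwise} and \eqref{eq:inverse}.

In (iii), Rad\'o's theorem shows that $\Phi_k\to\id$ uniformly, because the M\"obius maps which restore our normalization tend to the identity. Hence $\psi_k\to\id$ uniformly. The formulas of Step 1 then show that $\Psi_k\to\id$ uniformly, and in $C^1$ away from the real axis. For large $k$ we have $\tilde\Psi_k^{-1}(A_\delta)\subset\{s<2\delta\}$ and $\omega_k(8\delta)\le9\delta$. Now (iii) follows from \eqref{eq:collar} and \eqref{eq:inverse}.
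\end{proof}

Let $R$ be a rectangle of diameter $\ell_R$ and aspect ratio at most $3$. After scaling, it is bi-Lipschitz equivalent to a disc with a universal constant. Thus every positively oriented Jordan curve $\gamma\in W^{1,p}(\partial R;\R^2)$ with interior $U$ has a filling $f\colon R\to\overline U$ which satisfies (ii) and
\begin{equation}\label{eq:rect}
\int_R\Theta(\nabla f)\dd x\le C\ell_R\int_{\partial R}|\gamma'|^p\dd\HH+C\int_UG_\gamma^q\dd w .
\end{equation}

\section{Proof of Theorem \ref{thm:approx}}\label{sec:approx}

We call an elastic deformation \emph{regular} at $x$ if $\nabla y$ and $(\nabla y)^{-1}$ are essentially bounded near $x$. Equivalently, $y$ is bi-Lipschitz near $x$. We begin with an injective cut-off.

\begin{lemma}[Cut-off]\label{lem:cutoff}
Let $A=B_{5/4}\setminus\overline{B_{4/5}}$, and let $v_k\in\Ael(A)$ converge uniformly to $\id$. Assume that the restrictions $\gamma_k$ of $v_k$ to $\partial B_1$ are bounded in $W^{1,p}(\partial B_1)$, and that
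\begin{equation}\label{eq:noconc}
\lim_{\delta\to0}\limsup_{k\to\infty}\int_{\{||x|-1|<\delta\}}\Theta(\nabla v_k)\dd x=0 .
\end{equation}
For every $\eps>0$ there is $\delta\in(0,\eps)$ such that, for large $k$, the curve $\gamma_k$ has injective continuous Sobolev extensions $f_k^-$ to $\overline{B_1}$ and $f_k^+$ to $\R^2\setminus B_1$ with
\[
f_k^\pm=\id\ \text{ on }\{\pm(|x|-1)\ge\delta\},\qquad\int_{\{0<\pm(|x|-1)<\delta\}}\Theta(\nabla f_k^\pm)\dd x\le\eps .
\]
The map $f_k^-$ is regular in $B_1$ and has property {\rm(ii)} of Proposition \ref{prop:fill}.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:twopoint}, $\gamma_k$ is a Jordan curve, and it is positively oriented for large $k$. Let $f_k$ be its filling. With $E=\{||x|-1|<9\delta\}$, Lemma \ref{lem:twopoint} gives $G^{9\delta}_{\gamma_k}\le C(\mathrm Mg_E^r)^{1/r}$. By Proposition \ref{prop:fill}(iii) and \eqref{eq:g},
\[
\int_{A_\delta}\Theta(\nabla f_k)\dd x\le C\delta\int_{\partial B_1}|\gamma_k'|^p\dd\HH+C\int_E\Theta(\nabla v_k)\dd x
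\]
for large $k$. The right-hand side is as small as we wish if $\delta$ is small and $k$ is large.

Choose a smooth function $\chi$ with $\chi=0$ on $B_{1-\delta}$ and $\chi=1$ outside $B_{1-\delta/2}$. Put $f_k^-=\id+\chi(f_k-\id)$. On $\overline{B_{1-\delta/4}}$ this map tends to $\id$ in $C^1$. So for large $k$ it is injective there, and it has the same image as $f_k$ because the two agree on the boundary. The interpolation costs at most $C\delta$. Thus $f_k^-$ has all the stated properties.

To obtain $f_k^+$, apply the result to $\iota\circ v_k\circ\iota$, where $\iota(x)=x/|x|^2$, and conjugate back. Near the unit circle $\iota$ is bi-Lipschitz, so energies change only by a bounded factor.
\end{proof}

\begin{lemma}[Affine replacement]\label{lem:affine}
Let $y\in\Ael(\Omega)$. For a.e.\ $x_0\in\Omega$ and every $\eps>0$ there are arbitrarily small discs $B$ centered at $x_0$, concentric discs $B'\subset B$, and maps $y_B\in\Ael(\Omega)$ such that:
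\begin{itemize}
\item[(a)] $y_B=y$ outside $B$, $y_B(B)=y(B)$, and $\nabla y_B=\nabla y(x_0)$ in $B'$;
\item[(b)] $\int_{B\setminus B'}\big(\Theta(\nabla y_B)+\Theta(\nabla y)\big)\dd x\le\eps|B|$;
\item[(c)] $y_B$ is regular wherever $y$ is.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x_0$ be a point of differentiability of $y$ and a Lebesgue point of $\Theta(\nabla y)$, with $F=\nabla y(x_0)$ and $\det F>0$. By Fubini's theorem there are radii $\rho_k\to0$ such that the maps
\[
v_k(x)=\rho_k^{-1}F^{-1}\big(y(x_0+\rho_kx)-y(x_0)\big)
\]
are bounded in $W^{1,p}(\partial B_1)$. They converge uniformly to $\id$. They satisfy \eqref{eq:noconc}, because $\Theta(F\nabla v_k)\to\Theta(F)$ in $L^1(B_2)$. Apply Lemma \ref{lem:cutoff} with a tolerance which is small in terms of $\eps$ and $F$. Then replace $v_k$ by $f_k^-$ in $B_1$ and scale back.
\end{proof}

\begin{proposition}[Local regularization]\label{prop:local}
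Let $y\in\Ael(\Omega)$ and $\eps>0$. Let $K\subset N\Subset\Omega$ with $K$ compact and $N$ open. There is $\tilde y\in\Ael(\Omega)$, equal to $y$ outside $N$ and with the same image, which is regular on $K$ and wherever $y$ is, and which satisfies
\[
\|\tilde y-y\|_\infty+\|\tilde y^{-1}-y^{-1}\|_\infty+\|\nabla\tilde y-\nabla y\|_p+\|\Theta(\nabla\tilde y)-\Theta(\nabla y)\|_1\le\eps .
\]
\end{proposition}

\begin{proof}
Every modification below takes place in small cells and preserves the image of each cell. Thus the two uniform norms can be made as small as we like. Fix $\eps'>0$.

\emph{Step 1: Affine pieces.} By Vitali's theorem, we select finitely many disjoint discs $B_i\subset N$ from Lemma \ref{lem:affine}, applied with $\eps'$, such that $\int_{K\setminus\bigcup B_i}\Theta(\nabla y)\le\eps'$. We take their centers $x_i$ to be Lebesgue points, and the discs so small that
\[
\int_{B_i}\big(|\nabla y-\nabla y(x_i)|^p+|\Theta(\nabla y)-\Theta(\nabla y(x_i))|\big)\dd x\le\eps'|B_i| .
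\]
Let $y^0$ be the result of all the replacements. With $C$ now depending also on $|\Omega|$, we have
\[
\|\nabla y^0-\nabla y\|_p^p+\|\Theta(\nabla y^0)-\Theta(\nabla y)\|_1\le C\eps' .
\]
The map $y^0$ is regular on $K\setminus Z_0$, where $Z_0=K\setminus\bigcup B_i'$ is compact. There is an open set $N'$ with $Z_0\subset N'\subset N$ and $\int_{N'}\Theta(\nabla y^0)\le C\eps'$.

\emph{Step 2: Three grids.} For $j=1,2,3$ we construct $y^j$ and a compact set $Z_j\subset Z_{j-1}$. Choose a square grid, parallel to the axes, with mesh size $h$ so small that the $3h$-neighborhood of $Z_0$ lies in $N'$. Let $L_j$ be the union of its lines. By averaging over translations, we can arrange that $L_j$ shares no line with the previous grids, that $y^{j-1}$ is absolutely continuous along $L_j\cap N'$, and that
\[
h\int_{L_j\cap N'}|\nabla y^{j-1}|^p\dd\HH\le C\int_{N'}|\nabla y^{j-1}|^p\dd x .
\]
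In each closed square $R$ of the grid which meets $Z_{j-1}$, replace $y^{j-1}$ by the filling of its boundary values $\gamma_R$. The result $y^j$ is a Sobolev homeomorphism with the same image. The interiors of the curves $\gamma_R$ are disjoint. Lemma \ref{lem:twopoint}(a) gives $G_{\gamma_R}\le C(\mathrm Mg_{N'}^r)^{1/r}$, where $g_{N'}$ is associated with $y^{j-1}$. Summing \eqref{eq:rect} and using \eqref{eq:g}, we find
\[
\int_{N'}\Theta(\nabla y^j)\dd x\le C\int_{N'}\Theta(\nabla y^{j-1})\dd x .
\]
The map $y^j$ is regular inside the filled squares. By Proposition \ref{prop:fill}(ii), it is also regular wherever $y^{j-1}$ is. Hence it is regular on $K\setminus Z_j$, where $Z_j:=Z_{j-1}\cap L_j$.

A point of $L_1\cap L_2\cap L_3$ would lie on two parallel lines from different grids, which is impossible. So $Z_3=\emptyset$. The map $\tilde y=y^3$ differs from $y^0$ only in $N'$, where both have energy at most $C\eps'$. It remains to choose $\eps'$ small.
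\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Cover $\Omega$ by compact sets $K_j\subset N_j\Subset\Omega$, $j\ge1$, where the open sets $N_j$ form a locally finite family. Apply Proposition \ref{prop:local} successively to $(K_j,N_j)$, with tolerance $2^{-j-2}\min\{1/k,\dist(N_j,\partial\Omega)\}$. The maps obtained are locally eventually constant. Their limit $y_k$ is injective and regular everywhere, and $y_k-y\in W_0^{1,p}$.

At the $j$-th step, the preimage of a given point of $y(\Omega)$ moves by at most $2^{-j-2}$ times its distance from $\partial\Omega$. It therefore stays in a compact set and is eventually constant. Thus $y_k(\Omega)=y(\Omega)$.

As $k\to\infty$, we have $y_k\to y$ in $W^{1,p}$, $y_k^{-1}\to y^{-1}$ uniformly, and $\Theta(\nabla y_k)\to\Theta(\nabla y)$ in $L^1$. By Vitali's convergence theorem, $W(\nabla y_k)\to W(\nabla y)$ in $L^1$. In the same way,
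\[
\|\nabla y_k^{-1}\|_q^q=\int_\Omega|(\nabla y_k)^{-1}|^q\det\nabla y_k\dd x\to\|\nabla y^{-1}\|_q^q .
\]
Together with the uniform convergence, this gives $y_k^{-1}\to y^{-1}$ in $W^{1,q}$.
\end{proof}

\begin{corollary}[Test maps of finite energy]\label{cor:test}
Assume \eqref{W}. Let $B$ be a disc and $\det F>0$. If $v\in W^{1,p}(B;\R^2)$ equals $Fx$ near $\partial B$, then
\[
\int_BW(\nabla v)\dd x\ge|B|\,W^{\rm qc}(F).
\]
In particular, $W$ is quasiconvex if and only if $W=W^{\rm qc}$.
\end{corollary}

\begin{proof}
We may assume that the integral is finite. Then $\det\nabla v>0$ a.e. The degree of $v$ is $1$ in $FB$ and $0$ outside, so $v\in\Ael(B)$. Apply Proposition \ref{prop:local} with a compact set $K$ outside which $v$ is affine. We obtain bi-Lipschitz maps of $\overline B$ with boundary values $Fx$, whose energies converge to that of $v$. This proves the inequality.

If $W$ is quasiconvex, then $W=W^{\rm qc}$ by definition. Conversely, if $W=W^{\rm qc}$, apply the inequality to $Fx+\varphi$, with $\varphi$ extended by zero to a larger disc.
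\end{proof}

\section{Proof of Theorems \ref{thm:lower}--\ref{thm:existence}}\label{sec:lower}

The remaining ingredient is the removal of short cracks. The energy of the original maps may concentrate near the cracks, but the energy of the inserted pieces must vanish.

\begin{proposition}[Removal of short cracks]\label{prop:remove}
Let $v_k\in\A(B_8)$ satisfy
\[
v_k\to\id\ \text{ in measure},\qquad\sup_k\int_{B_8}\Theta(\nabla v_k)\dd x<\infty,\qquad\HH(J_{v_k})\to0 .
\]
For large $k$ there are $\hat v_k\in W^{1,p}(B_1;\R^2)$ and open sets $H_k$ such that $\hat v_k=v_k$ a.e.\ in $B_1\setminus H_k$, and
\[
|H_k|+\int_{H_k\cap B_1}\Theta(\nabla\hat v_k)\dd x\to0 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Choice of the thresholds.} Choose integers $n_k\to\infty$ such that $\kappa^{-2n_k-2}\HH(J_{v_k})\to0$. The sets $O_{\kappa^{2j+2}}\setminus O_{\kappa^{2j}}$, $j=1,\dots,n_k$, associated with $v_k$ are disjoint. So there is $\lambda=\lambda_k\in[\kappa^{2n_k},\kappa^2]$ such that, with
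\[
H_k:=O_{\kappa^2\lambda},\qquad E_k:=B_8\cap H_k\setminus O_\lambda,
\]
we have
\begin{equation}\label{eq:pigeon}
\int_{E_k}\Theta(\nabla v_k)\dd x\le\frac1{n_k}\int_{B_8}\Theta(\nabla v_k)\dd x\to0 .
\end{equation}
By (O1), $H_k$ is covered by discs of vanishing total radius, and so $|H_k|\to0$. From now on we omit $k$. Put $\Lambda(x)=\dist(x,\R^2\setminus H)$, which is at most $1$ for large $k$.

Let $\mathcal D$ be the set of points where both partial derivatives of $v$ exist in the classical sense and form a matrix with positive determinant. By slicing, $\mathcal D$ has full measure. We call a closed segment parallel to an axis \emph{good} if:
\begin{itemize}
\item it misses $O_{\kappa\lambda}$ and consists of points of approximate continuity of $v$;
\item the restriction of $v$ to it is in $W^{1,p}$, with derivative given by $\nabla v$;
\item $\HH$-a.e.\ point of it lies in $\mathcal D$.
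\end{itemize}
On almost every line parallel to an axis, all closed subsegments in $B_2$ which miss $O_{\kappa\lambda}$ are good. By Lemma \ref{lem:twopoint}(b), $v$ is injective on the union of all good segments contained in $B_2$.

\emph{Step 2: A subdivision with good sides.} By (O1) and Chebyshev's inequality, there is a square $Q=[-t,t]^2$, with $1<t<7/5$, which has good sides and satisfies
\begin{equation}\label{eq:sideQ}
\int_{\partial Q}\Lambda|\nabla v|^p\dd\HH\le C\int_{B_2\setminus O_{\kappa\lambda}}\Lambda|\nabla v|^p\dd x .
\end{equation}
We can also require that $\int_{\partial Q}|\nabla v|^p$ stays bounded and that $\int_{\partial Q}\min\{|v-\id|,1\}\to0$ as $k\to\infty$. Then $v|_{\partial Q}$ is uniformly close to the identity. Thus it is a positively oriented Jordan curve.

We subdivide $Q$ recursively into closed rectangles with good sides and aspect ratio at most $3$. A rectangle $R$ is \emph{final} if $\Lambda\ge\ell_R$ on $R$. Final rectangles are not divided further.

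If $R$ is not final, it lies in a disc $B(a,2\ell_R)$ with $a\notin H$. By (O2), the projection of $R\cap O_{\kappa\lambda}$ onto the longer side of $R$ has length at most $40\kappa\ell_R$. So at least half of the segments which cross $R$ perpendicularly to the middle third of that side are good and have both endpoints in $\mathcal D$. Among them we choose $S_R$ such that
\begin{equation}\label{eq:sideR}
\int_{S_R}\Lambda|\nabla v|^p\dd\HH\le\frac C{\ell_R}\int_{R\setminus O_{\kappa\lambda}}\Lambda|\nabla v|^p\dd x ,
\end{equation}
and we cut $R$ along $S_R$. The two parts have aspect ratio at most $3$ and diameter at most $(13/18)^{1/2}\ell_R$.

The final rectangles lie in $H$ and have disjoint interiors. Since $H$ is open, they cover $H\cap Q$.

\emph{Step 3: Orientation.} We claim that, for each rectangle $R$ of the construction, $\gamma_R:=v|_{\partial R}$ is a positively oriented Jordan curve. We also claim that the interiors $U_R$ are disjoint for distinct final rectangles.

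We argue by induction. Suppose that $\gamma_R$ is positively oriented and that $R$ is cut. By injectivity, the arc $v(S_R)$ meets $\gamma_R$ only at its endpoints. At an endpoint of $S_R$, the partial derivatives of $v$ exist and have positive determinant. So the arc leaves $\gamma_R$ transversally and to the left, that is, into $U_R$. Therefore $v(S_R)$ is a crosscut of $U_R$. It divides $U_R$ into two disjoint Jordan domains, whose positively oriented boundaries are the images of the boundaries of the two parts of $R$. This proves both claims.

\emph{Step 4: Energy of the fillings.} For each final $R$, let $f_R$ be the filling of $\gamma_R$. We estimate the two terms in \eqref{eq:rect}.

On a rectangle $P$ which is not final we have $\Lambda\le2\ell_P$. Since the diameters decrease geometrically, for a.e.\ $x$,
\[
\sum_{P\ni x,\ P\text{ not final}}\frac{\Lambda(x)}{\ell_P}\le C\,\mathbf 1_H(x).
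\]
On a final rectangle we have $\ell_R\le\Lambda$. Using \eqref{eq:sideQ}, \eqref{eq:sideR}, and $O_\lambda\subset O_{\kappa\lambda}$, we obtain
\begin{align*}
\sum_{R\text{ final}}\ell_R\int_{\partial R}|\nabla v|^p\dd\HH&\le\int_{\partial Q}\Lambda|\nabla v|^p\dd\HH+2\sum_{P\text{ not final}}\int_{S_P}\Lambda|\nabla v|^p\dd\HH\\
&\le C\int_E|\nabla v|^p\dd x .
\end{align*}

If $R$ is final and $a,b\in\partial R$, then $B(a,|a-b|)\subset H$. Hence Lemma \ref{lem:twopoint}(b) gives $G_{\gamma_R}\le C(\mathrm Mg_E^r)^{1/r}$. The sets $U_R$ are disjoint, so \eqref{eq:rect} and \eqref{eq:g} yield
\begin{equation}\label{eq:cost}
\sum_{R\text{ final}}\int_R\Theta(\nabla f_R)\dd x\le C\int_E\Theta(\nabla v)\dd x .
\end{equation}

\emph{Step 5: Gluing.} Define $\hat v=f_R$ in each final rectangle $R$, and $\hat v=v$ elsewhere in $Q$. Enumerate the final rectangles, and let $v^n$ be obtained by replacing $v$ in the first $n$ of them. No jump is created on their sides, because these consist of points of approximate continuity of $v$. Up to an $\HH$-null set, $J_v\cap Q$ is contained in $H$, and hence in the union of the final rectangles. Thus $\HH(J_{v^n}\cap Q)\to0$.

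The maps $v^n$ are uniformly bounded and converge a.e.\ to $\hat v$. Their gradients are bounded in $L^p$ by \eqref{eq:cost}. By \eqref{eq:Ambrosio}, $\hat v\in W^{1,p}$ in the interior of $Q$. The energy bound follows from \eqref{eq:cost} and \eqref{eq:pigeon}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
\emph{Step 1: The limit is admissible.} By \eqref{eq:Ambrosio}, the gradients and their determinants converge weakly. The second inequality in \eqref{eq:Thetafacts} and convexity give $\det\nabla y>0$ a.e. The convexity of $\Theta$ in $(F,\det F)$ then gives $\int_\Omega\Theta(\nabla y)<\infty$. Inequality \eqref{eq:CNweak} passes to the limit, because $\varphi(y_k)\to\varphi(y)$ boundedly and in measure. Thus $y\in\A(\Omega)$.

\emph{Step 2: Blow-up.} Pass to a subsequence which realizes the lower limit, and along which $W(\nabla y_k)\dd x$ and $\HH|_{J_{y_k}}$ converge weakly$^*$ to finite measures $\nu$ and $\nu'$. Let $x_0$ be a point such that:
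\begin{itemize}
\item $y$ is approximately differentiable at $x_0$, and $F=\nabla y(x_0)$ has positive determinant;
\item $\nu'$ has finite Lebesgue density at $x_0$;
\item the blow-ups of $\nu$ at $x_0$ converge to $m\dd x$, where $m=\frac{{\rm d}\nu}{{\rm d}x}(x_0)$.
\end{itemize}
Almost every point has these properties. It suffices to prove that $m\ge W^{\rm qc}(F)$. In the rest of the proof, constants may depend on $F$ and $C_W$.

A diagonal argument gives radii $\rho_k\to0$ and a subsequence such that the maps
\[
v_k(x)=\rho_k^{-1}F^{-1}\big(y_k(x_0+\rho_kx)-y(x_0)\big)
\]
belong to $\A(B_8)$ and satisfy
\[
v_k\to\id\ \text{ in measure},\qquad W(F\nabla v_k)\dd x\overset*\rightharpoonup m\dd x\ \text{ on }\overline{B_8},\qquad\HH(J_{v_k})\le C\rho_k\to0 .
\]
Here the last constant depends on the density of $\nu'$ at $x_0$.

\emph{Step 3: Reduction to homeomorphisms.} Let $\hat v_k$ be given by Proposition \ref{prop:remove}. Since $0\le W\le C_W\Theta$, for every closed set $S\subset B_1$ we have
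\begin{equation}\label{eq:upperdensity}
\limsup_{k\to\infty}\int_SW(F\nabla\hat v_k)\dd x\le m|S| .
\end{equation}
The gradients of $\hat v_k$ are bounded in $L^p$, and $\hat v_k\to\id$ in measure. Hence $\hat v_k\to\id$ uniformly on $\overline{B_1}$. For large $k$, the degree of $\hat v_k$ equals $1$ on $\hat v_k(B_{9/10})$. As $\det\nabla\hat v_k>0$ a.e., it follows that $\hat v_k\in\Ael(B_{9/10})$.

For Sobolev sequences we simply take $\hat v_k=v_k$. Condition \eqref{CN} is then not used, which will prove the last assertion of the theorem.

\emph{Step 4: Conclusion.} Choose $t_k\in(1/2,7/10)$ such that $\hat v_k$ is bounded in $W^{1,p}(\partial B_{t_k})$, and assume that $t_k\to t$. The maps $\tilde v_k(x)=\hat v_k(t_kx)/t_k$ satisfy the hypotheses of Lemma \ref{lem:cutoff}; condition \eqref{eq:noconc} follows from \eqref{eq:upperdensity} and \eqref{W}.

Given $\eps>0$, let $u_k=\tilde v_k$ in $B_1$ and $u_k=f_k^+$ outside $B_1$. Corollary \ref{cor:test}, applied to $Fu_k$ in $B_{1+2\eps}$, gives
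\[
|B_1|\,W^{\rm qc}(F)\le\int_{B_1}W(F\nabla\tilde v_k)\dd x+C\eps .
\]
By \eqref{eq:upperdensity}, the upper limit of the integral is at most $m|B_1|$. Letting $\eps\to0$ proves $W^{\rm qc}(F)\le m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relax}]
Fix $\eps>0$. By Vitali's theorem, choose finitely many disjoint discs $B_i\Subset\Omega$ from Lemma \ref{lem:affine}, of radius less than $\eps$, such that $\int_{\Omega\setminus\bigcup B_i}W(\nabla y)\le\eps$. The function $W^{\rm qc}(\nabla y)$ is integrable. We take the centers $x_i$ to be Lebesgue points of it, and the discs so small that
\[
|B_i|\,W^{\rm qc}(\nabla y(x_i))\le\int_{B_i}W^{\rm qc}(\nabla y)\dd x+\eps|B_i| .
\]
Perform the affine replacements. Then, in each $B_i'$, replace the affine map by a rescaled bi-Lipschitz map with the same boundary values, whose mean energy is at most $W^{\rm qc}(\nabla y(x_i))+\eps$.

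The resulting map $y_\eps\in\Ael(\Omega)$ equals $y$ outside the discs and preserves the image of each of them. It satisfies
\[
\int_\Omega W(\nabla y_\eps)\dd x\le\int_\Omega W^{\rm qc}(\nabla y)\dd x+C\eps ,
\]
with $C$ depending on $C_W$ and $|\Omega|$. Hence $y_\eps\to y$ uniformly and weakly in $W^{1,p}$. The opposite inequality for the limit of the energies is Theorem \ref{thm:lower}.

If (i) holds, then $W=W^{\rm qc}$, and (ii) follows from Theorem \ref{thm:lower} and \eqref{eq:Ambrosio}. By the Sobolev embedding, (ii) implies (iii). If (iii) holds, the first part of the theorem with $y(x)=Fx$ gives $W(F)\le W^{\rm qc}(F)$. So $W$ is quasiconvex by Corollary \ref{cor:test}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
In both cases $h$ is a competitor with finite energy. In case (a), a minimizing sequence has a subsequence converging in $L^1$, by \eqref{W} and Ambrosio's compactness theorem. The limit takes values in $\mathcal K$ and equals $h$ on $D$.

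In case (b), a minimizing sequence is bounded in $W^{1,p}$, because $p>2$ and $\Gamma\ne\emptyset$. A subsequence converges weakly and uniformly, so the boundary condition is preserved.

By Theorem \ref{thm:lower}, the limit satisfies \eqref{CN} whenever the sequence does. By the same theorem, \eqref{eq:Ambrosio}, and the identity $W=W^{\rm qc}$, the energy $\mathcal E$ is lower semicontinuous along the sequence. The term containing $V$ converges by dominated convergence. Hence the limit is a minimizer.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADF} S.~Almi, E.~Davoli, M.~Friedrich, \emph{Non-interpenetration conditions in the passage from nonlinear to linearized Griffith fracture}, arXiv:2204.10622.

\bibitem{Amb} L.~Ambrosio, \emph{On the lower semicontinuity of quasiconvex integrals in $SBV(\Omega,\R^k)$}, Nonlinear Anal. 23 (1994).

\bibitem{AFP} L.~Ambrosio, N.~Fusco, D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

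\bibitem{AFGKK} K.~Astala, D.~Faraco, A.~Guerra, A.~Koski, J.~Kristensen, \emph{Lower semicontinuity, Stoilow factorization and principal maps}, Commun. Pure Appl. Anal. 23 (2024).

\bibitem{Ball77} J.~M.~Ball, \emph{Convexity conditions and existence theorems in nonlinear elasticity}, Arch. Ration. Mech. Anal. 63 (1977).

\bibitem{Ball81} J.~M.~Ball, \emph{Global invertibility of Sobolev functions and the interpenetration of matter}, Proc. Roy. Soc. Edinburgh Sect. A 88 (1981).

\bibitem{Ball02} J.~M.~Ball, \emph{Some open problems in elasticity}, in: Geometry, mechanics, and dynamics, Springer, 2002.

\bibitem{BKa} B.~Bene\v{s}ov\'a, M.~Kampschulte, \emph{Gradient Young measures generated by quasiconformal maps in the plane}, SIAM J. Math. Anal. 47 (2015).

\bibitem{BK} B.~Bene\v{s}ov\'a, M.~Kru\v{z}\'ik, \emph{Characterization of gradient Young measures generated by homeomorphisms in the plane}, ESAIM Control Optim. Calc. Var. 22 (2016).

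\bibitem{BKsurvey} B.~Bene\v{s}ov\'a, M.~Kru\v{z}\'ik, \emph{Weak lower semicontinuity of integral functionals and applications}, SIAM Rev. 59 (2017).

\bibitem{BA} A.~Beurling, L.~Ahlfors, \emph{The boundary correspondence under quasiconformal mappings}, Acta Math. 96 (1956).

\bibitem{CN} P.~G.~Ciarlet, J.~Ne\v{c}as, \emph{Injectivity and self-contact in nonlinear elasticity}, Arch. Ration. Mech. Anal. 97 (1987).

\bibitem{CD} S.~Conti, G.~Dolzmann, \emph{On the theory of relaxation in nonlinear elasticity with constraints on the determinant}, Arch. Ration. Mech. Anal. 217 (2015).

\bibitem{CFI} S.~Conti, M.~Focardi, F.~Iurlano, \emph{Integral representation for functionals defined on $SBD^p$ in dimension two}, Arch. Ration. Mech. Anal. 223 (2017).

\bibitem{DL} G.~Dal Maso, G.~Lazzaroni, \emph{Quasistatic crack growth in finite elasticity with non-interpenetration}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010).

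\bibitem{DP} S.~Daneri, A.~Pratelli, \emph{Smooth approximation of bi-Lipschitz orientation-preserving homeomorphisms}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014).

\bibitem{FM} I.~Fonseca, S.~M\"uller, \emph{Quasi-convex integrands and lower semicontinuity in $L^1$}, SIAM J. Math. Anal. 23 (1992).

\bibitem{GM} J.~B.~Garnett, D.~E.~Marshall, \emph{Harmonic measure}, Cambridge University Press, 2005.

\bibitem{GP} A.~Giacomini, M.~Ponsiglione, \emph{Non-interpenetration of matter for SBV deformations of hyperelastic brittle materials}, Proc. Roy. Soc. Edinburgh Sect. A 138 (2008).

\bibitem{HK} S.~Hencl, P.~Koskela, \emph{Regularity of the inverse of a planar Sobolev homeomorphism}, Arch. Ration. Mech. Anal. 180 (2006).

\bibitem{HP} S.~Hencl, A.~Pratelli, \emph{Diffeomorphic approximation of $W^{1,1}$ planar Sobolev homeomorphisms}, J. Eur. Math. Soc. 20 (2018).

\bibitem{IKO} T.~Iwaniec, L.~V.~Kovalev, J.~Onninen, \emph{Diffeomorphic approximation of Sobolev homeomorphisms}, Arch. Ration. Mech. Anal. 201 (2011).

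\bibitem{Kov12} L.~V.~Kovalev, \emph{Sharp distortion growth for bilipschitz extension of planar maps}, Conform. Geom. Dyn. 16 (2012).

\bibitem{Kov19} L.~V.~Kovalev, \emph{Optimal extension of Lipschitz embeddings in the plane}, Bull. Lond. Math. Soc. 51 (2019).

\bibitem{Morrey} C.~B.~Morrey, \emph{Quasi-convexity and the lower semicontinuity of multiple integrals}, Pacific J. Math. 2 (1952).

\bibitem{Pom} Ch.~Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.

\bibitem{Pratelli} A.~Pratelli, \emph{On the bi-Sobolev planar homeomorphisms and their approximation}, Nonlinear Anal. 154 (2017).

\end{thebibliography}

\end{document}
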